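\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amstext,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{babel}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title{A Zero-One Law and a Schreier Formula for Microstates Free Entropy Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a II$_1$ factor has a finite generating set whose microstates free entropy dimension exceeds $1$. We prove that for every $n\geq2$ a generic $n$-tuple of self-adjoint elements generates the factor and has the largest possible dimension, namely $n$. As an application, the existence of such generators passes to all finite index subfactors, and the Schreier formula for free entropy dimension proposed by Shlyakhtenko holds for every finite index inclusion. The main tool is a sum-product estimate for entropy whose constants do not depend on the dimension of the ambient space.
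\end{abstract}

\maketitle

\section{Introduction.}

Voiculescu's free entropy dimension $\delta_0$ \cite{V2,V3} of $n$ self-adjoint operators is at most $n$, and it equals $n$ for a free semicircular system. A generating $n$-tuple with $\delta_0=n$ is therefore the entropy theory's version of a free basis. In group theory, a subgroup of index $k$ in $\mathbb{F}_n$ again has a free basis, of size $1+k(n-1)$. This led Shlyakhtenko \cite{S1} to propose that, for a finite index inclusion of II$_1$ factors $M_0\subset M_1$, every generating set of either factor can be matched with a generating set of the other so that
\begin{equation}\label{eq:schreier}
\delta_0(S_0)-1=[M_1:M_0]\,(\delta_0(S_1)-1),\qquad M_i=W^*(S_i).
\end{equation}
(We place the index as in the formula for groups.) Jung \cite{J3} had obtained an inequality $\delta_0(S_1)\leq\delta_0(S_0)$. For crossed products by finite abelian groups, \cite{S1} proves an approximate inequality for the non-microstates dimension. Garcia Guinto \cite{GG} proved Schreier formulas for dimensions of spaces of derivations under crossed products by finite groups.

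The isomorphism of the free group factors \cite{O1} shows that $\delta_0$ depends on the generators. What it still detects is whether some generating set has $\delta_0>1$. We call such a factor \emph{large}. For example, if $G$ is a finitely presented sofic ICC group, then $L(G)$ is large exactly when $\beta_1^{(2)}(G)>0$ \cite{S2}. The constructions of generators of maximal dimension that we know of start from a free variable or from a derivation. Neither is available in a general large factor. As far as we know, neither is available even in an arbitrary index $2$ subfactor of $L(\mathbb{F}_2)$.

We show that neither is needed. Our main result, Theorem \ref{thm:main}, says that if $M$ is large and $n\geq2$, then
\[
W^*(X_1,\dots,X_n)=M\qquad\text{and}\qquad\delta_0(X_1,\dots,X_n)=n
\]
for a comeager set of $n$-tuples of self-adjoint contractions in $M$. So any excess of $\delta_0$ over $1$, on any number of generators, forces the existence of free bases of every size in the above sense. For the remaining $R^\omega$-embeddable factors, every generating tuple has $\delta_0=1$.

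In Section \ref{sec:app} we deduce that every value in $[1,n]$ is attained on a generating $n$-tuple of a large factor, that largeness passes to finite index subfactors and extensions, and that (\ref{eq:schreier}) holds for all finite index inclusions. In particular, every finite index subfactor of a free group factor is generated by $n$ self-adjoint elements with $\delta_0=n$. The two generating sets in (\ref{eq:schreier}) are not obtained from one another by a rewriting procedure, and we do not decide whether these subfactors are themselves free group factors.

The proof considers the largest entropy per coordinate, $\rho\in[0,1]$, that can be achieved by arbitrarily long tuples. A magnification argument gives $\rho>0$. If $V$ and $W$ are parts of a nearly extremal tuple, then no combination $V+aWb$ has much more entropy than $V$. Thus the microstates of $W$ behave like an approximate $M$-bimodule of matrices. We show that such an object has full dimension, which gives $\rho=1$.

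This strategy is modeled on Bourgain's projection theorem \cite{B} and on sum-product condensers \cite{BKSSW}. The multiscale use of entropy follows Hochman \cite{H}. Since our ambient dimension tends to infinity before the scale tends to zero, we cannot use the higher dimensional projection theorem \cite{He} or the central limit theorem. Instead we add copies of $W$ that are all weakly correlated with a single Gaussian vector, and average as in Maurey's empirical method. Sums of dependent copies are controlled by an inequality of Green, Manners and Tao \cite{GMT}. The magnification argument combines linearized covering estimates in the style of Jung \cite{J4} with the large derivatives of long free words used in \cite{O1}.

\section{Estimates on microstates free entropy dimension.}

\subsection{Covering numbers and entropy.}

All factors are II$_1$ factors with separable predual. By \cite{O2}, each is generated by two self-adjoint elements. A \emph{tuple} is a finite tuple of self-adjoint elements, normed by $\|X\|_2^2=n^{-1}\sum\tau(X_i^2)$. We write $\B_n(M)$ for the complete metric space of $n$-tuples of contractions in $M$. Logarithms are to base $2$, and $t$ is a non-negative integer.

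For a tuple $X$ in $M$, let
\[
K_t(X)=\inf_{Z,m,\gamma}\ \limsup_{N\to\infty}N^{-2}\log\operatorname{cov}\big(\Gamma(X:Z;m,N,\gamma),2^{-t}\big),\qquad
\delta_0(X:M)=\limsup_{t\to\infty}\frac{K_t(X)}{t}.
\]
Here $Z$ ranges over tuples in $M$, $\Gamma$ is Voiculescu's space of microstates for $X$ in the presence of $Z$, with norm cutoffs exceeding the norms of the variables, and $\operatorname{cov}$ is the $\|\cdot\|_2$ covering number. We use the following standard facts; see \cite{J1,J2,Hay}.
\begin{enumerate}
\item[(K1)] For an $n$-tuple $X$, a tuple $Y$ and a polynomial map $P$, we have, up to errors bounded in $t$,
\[
K_t(X)\leq nt,\qquad K_t(X,Y)\leq K_t(X)+K_t(Y),\qquad K_t(P(X))\leq K_t(X).
\]
\item[(K2)] If $X,Y$ are $n$-tuples and $\|X-Y\|_2\leq2^{-t}$, then $K_t(X)\leq K_t(Y)+C_n$.
\item[(K3)] If $X$ generates $M$, then $\delta_0(X:M)=\delta_0(X)$. This number is at least $1$ if $M$ embeds in $R^\omega$, and is $-\infty$ otherwise.
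\item[(K4)] If $X$ and a projection $e$ lie in a finite dimensional subalgebra and $Z$ lies in $eMe$, then
\[
\delta_0(X,Z:M)\leq1+\tau(e)^2\delta_0(Z:eMe).
\]
\end{enumerate}
For (K4), conjugate the microstates of the finite dimensional algebra into a fixed position and recall that $\dim U(N)=N^2$. By (K1) and (K3), $M$ is large as soon as some tuple has $\delta_0(X:M)>1$.

Give $\mathbb{R}^D$ the norm $\|v\|^2=D^{-1}\sum v_\nu^2$. The trace $\tr$ and the Schatten norms $\|\cdot\|_p$ of operators are normalized. Fixing an isometry $M_N^{sa}\cong\mathbb{R}^{N^2}$, we regard a $J$-tuple of matrices as a vector with $D=JN^2$. For a random vector $V$ and a $\sigma$-algebra $\mathcal{F}$, put
\[
[V]_t=\lfloor2^tV\rfloor\in\mathbb{Z}^D,\qquad H_t(V\mid\mathcal{F})=D^{-1}H([V]_t\mid\mathcal{F}),
\]
where $H$ is Shannon entropy. Then $0\leq H_{t+1}-H_t\leq1$. No implied constant below depends on $D$.
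\begin{enumerate}
\item[(E)] Let $V'$ be $\mathcal{F}$-measurable and $u\geq0$. If $\E\|V-V'\|^2\leq4^{u-t}$, then $H_t(V\mid\mathcal{F})\leq u+O(1)$. If $\|V-V'\|\leq2^{u-t}$ always and $V-V'$ lies in an $\mathcal{F}$-measurable subspace of dimension at most $\kappa D$, then $H_t(V\mid\mathcal{F})\leq\kappa u+O(1)$.
\end{enumerate}
The first assertion is the maximum entropy bound for integer variables with given second moment. The second follows from it by covering a ball in the subspace. Consequently $H_t$ changes by $O(1)$ under translations and orthogonal maps, and by at most $u+O(1)$ under dilation by $2^{\pm u}$. Likewise, rounding a bounded number of vectors before or after adding them makes a difference of $O(1)$. We use this without further mention.

The Ruzsa distance between finitely supported $\mathbb{Z}^D$-valued variables is
\[
d(X,Y)=H(X'-Y')-\tfrac12H(X)-\tfrac12H(Y),
\]
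where $X',Y'$ are independent copies. It is symmetric, satisfies the triangle inequality, and is at least $\frac12|H(X)-H(Y)|$. Write $(X|Z)$ for the conditional law of $X$ given $Z$, which is a function of $Z$. The entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma A.2]{GGMT} states that for $Z=X+Y$,
\begin{equation}\label{eq:BSG}
\E\,d\big((X|Z),(Y|Z)\big)\leq3I(X;Y)+2H(Z)-H(X)-H(Y).
\end{equation}
For real vectors we set $d_\ell(X,Y)=D^{-1}d([X]_\ell,[Y]_\ell)$.

\begin{lem}\label{lem:ruzsa}
Let $X_1,\dots,X_r,Y$ be finitely supported random vectors with any joint law. Then
\[
H_\ell(X_1+\dots+X_r)\leq H_\ell(Y)+4\sum_id_\ell(X_i,Y)+O(r).
\]
\end{lem}

\begin{proof}
After rounding, we may work with integer vectors. Take $Y$ and a copy $Y'$ independent of each other and of the $X_i$. If $Y$ is independent of a pair $(A,B)$, submodularity gives
\[
H(A-B)+H(A,B,Y)\leq H(A-Y,B-Y)+H(A,B).
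\]
Hence $H(A-B)\leq H(A-Y)+H(B-Y)-H(Y)$, as observed in \cite{GMT}. Put $e(X)=H(X-Y)-H(Y)$ and take $A=X_1$, $B=Y'-X_2$. We obtain
\[
e(X_1+X_2)\leq e(X_1)+H(Y'-X_2-Y)-H(Y)\leq e(X_1)+e(X_2)+d(Y,Y).
\]
The last step is the inequality $H(U+V+W)+H(U)\leq H(U+V)+H(U+W)$ for independent variables. Now iterate, and use $H(X)\leq H(Y)+e(X)$, $e(X_i)\leq2d(X_i,Y)$ and $d(Y,Y)\leq2d(X_i,Y)$.
\end{proof}

\subsection{Sums of rotated copies of a random vector.}

Call a finitely supported random orthogonal map $T$ of $\mathbb{R}^D$ \emph{$\eta$-mixing} if
\[
\|\E[TCT^{-1}]-\tr(C)1\|_1\leq\eta\|C\|_2\qquad\text{for every operator }C.
\]
The next lemma is our sum-product estimate. It says that a vector with positive entropy at all scales cannot be nearly invariant under addition, small dilations and a mixing family of rotations, unless it has almost full entropy.

\begin{lem}\label{lem:sum}
For $\alpha,\kappa\in(0,1)$ there are $r,s_0\in\mathbb{N}$ and $\eta>0$ such that the following holds in every dimension $D$. Let $s,\ell$ be integers with $s_0\leq s\leq\kappa\ell/10$. Let $X$ be a finitely supported random vector with
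\begin{equation}\label{eq:spread}
H_{t+s}(X)-H_t(X)\geq\alpha s,\qquad0\leq t\leq\ell-s.
\end{equation}
Let $A=2^{-u}T$, where $T$ is $\eta$-mixing and $u$ is independent and uniform on $\{1,\dots,s\}$. Then for every finitely supported $Y$,
\[
H_\ell(Y)+4r\,\E_A\,d_\ell(AX,Y)\geq(1-\kappa)\ell.
\]
\end{lem}

\begin{proof}
We choose integers $L$, $w\geq L$ and $r_0$ successively, each large in terms of $\alpha$, $\kappa$ and the earlier choices. Put
\[
\eta=2^{-3w},\qquad m=\eta^{-4},\qquad r=mr_0.
\]

\emph{Step 1: representing $X$ by Gaussians.} Expand the coordinates of $X$ in base $2^L$, with the integer part as level $0$. Order the digits first by level and then by coordinate. Let $g_0,g_1,\dots$ be independent standard Gaussian vectors in $\mathbb{R}^D$. Generate the digit of level $j$ and coordinate $\nu$ as the nondecreasing function of $g_{j,\nu}$ that has the correct conditional law given the earlier digits. This gives $X=f(g_0,g_1,\dots)$, with $[X]_{jL}$ a function of $g_0,\dots,g_j$. Put
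\[
\xi_j=2^{jL}X-[X]_{jL}\in[0,1)^D,\qquad C_j=\E[\xi_jg_{j+1}^{\mathsf T}\mid g_0,\dots,g_j],\qquad c_j=\E\tr C_j.
\]
Bessel's inequality gives $\|C_j\|_2\leq1$.

Call $j$ \emph{good} if $H_{(j+1)L}(X)-H_{jL}(X)\geq\alpha L/2$. We claim that then
\begin{equation}\label{eq:corr}
c_j\geq2^{-L-1}.
\end{equation}
Conditionally on the earlier Gaussians, a digit of level $j+1$ is a nondecreasing function $b(\gamma)$ of a standard normal variable $\gamma$. Chebyshev's association inequality on each half-line gives
\[
\E[b(\gamma)\gamma]=\E\big[|b(\gamma)-b(0)|\,|\gamma|\big]\geq\mu/2,\qquad\text{where }\mu=\E|b(\gamma)-b(0)|.
\]
The conditional entropy of this digit is at most $\log(1+\mu)+O(1)$. By the chain rule and concavity, the mean of $\mu$ over the coordinates and the conditioning is at least $2$ once $\alpha L$ is large. The corresponding coordinate of $2^L\xi_j$ differs from $b(\gamma)$ by a variable in $[0,1)$, whose covariance with $\gamma$ is at most $1/2$ in absolute value. This proves (\ref{eq:corr}).

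\emph{Step 2: weakly correlated copies.} Let $T_1,\dots,T_m$ be independent copies of $T$. Let $g,h^{(1)},\dots,h^{(m)}$ be independent Gaussian sequences as above, independent of the $T_i$. Define
\[
g_j^{(i)}=\eta T_i^{-1}g_j+\sqrt{1-\eta^2}\,h_j^{(i)},\qquad X_i=f(g^{(i)}),\qquad S=\frac1m\sum_iT_iX_i.
\]
Given the rotations, each $X_i$ has the law of $X$. Write $\xi_j^{(i)}$ and $C_j^{(i)}$ for the associated variables.

Fix $j$. Let $\mathcal{G}$ be generated by the rotations and all Gaussians of level at most $j$. Given $\mathcal{G}$ and $g$, the $\xi_j^{(i)}$ are independent. So $m^{-1}\sum T_i\xi_j^{(i)}$ is within $m^{-1/2}=\eta^2$ of its conditional expectation in $L^2$. Expand $\xi_j^{(i)}$ in Hermite polynomials of $(g_l^{(i)})_{l>j}$. Taking the conditional expectation replaces $g_l^{(i)}$ by $T_i^{-1}g_l$ and multiplies the terms of degree $a$ by $\eta^a$. The terms of degree at least $2$ therefore contribute at most $\eta^2$ in $L^2$. Dividing by $\eta$, we find
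\begin{equation}\label{eq:expansion}
2^{jL+3w}S=S_0+\bar Cg_{j+1}+e,\qquad\bar C=\frac1m\sum_iT_iC_j^{(i)}T_i^{-1},\qquad\E\|e\|^2\leq4\eta^2.
\end{equation}
Here $S_0$ and $\bar C$ are measurable for $\mathcal{E}=\sigma(\mathcal{G},g_{j+2},g_{j+3},\dots)$, and $g_{j+1}$ is independent of $\mathcal{E}$.

The same Hermite expansion, taken over all levels, shows that the conditional expectation of $C_j^{(i)}-\E C_j$ given $g$ and the rotations has $L^2$ norm at most $\eta$. These matrices are conditionally independent. Hence replacing each $C_j^{(i)}$ by $\E C_j$ changes $\bar C$ by at most $\eta+m^{-1/2}$ in $L^2$. The resulting average of independent matrices is within $m^{-1/2}$ of $\E[T(\E C_j)T^{-1}]$. By mixing,
\begin{equation}\label{eq:flat}
\E\|\bar C-c_j1\|_1\leq4\eta.
\end{equation}

\emph{Step 3: an interval of almost full entropy.} Suppose that $j$ is good, and let $t=jL+3w$. Since $\|\bar C\|_2\leq1$, (\ref{eq:expansion}) and (E) give $H_t(S\mid\mathcal{E})=O(1)$.

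Let $\Pi$ project onto the span of the left singular vectors of $\bar C-c_j1$ with singular values at most $2^{-w}$. By (\ref{eq:flat}), $\E\tr(1-\Pi)\leq4\cdot2^{-2w}$. Therefore
\[
\E\|\Pi(2^tS-S_0)-c_jg_{j+1}\|^2=O(2^{-2w}).
\]
By (\ref{eq:corr}), we can estimate $g_{j+1}$ from $[S]_{t+w}$ and $\mathcal{E}$ with mean square error $O(4^{L-w})$. Estimating a standard Gaussian vector with mean square error $\sigma^2$ requires at least $\log(1/\sigma)$ bits of mutual information per coordinate. Thus
\begin{equation}\label{eq:window}
H_{t+w}(S\mid\mathcal{E})-H_t(S\mid\mathcal{E})\geq w-L-O(1).
\end{equation}
This remains true if an $\mathcal{E}$-measurable vector is added to $S$.

\emph{Step 4: filling in the scales.} Let $S_1,\dots,S_{r_0}$ be independent copies of the whole construction, and let $\mathcal{T}$ be generated by all their rotations. For $u_1,\dots,u_{r_0}\in\{1,\dots,s\}$ put
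\[
\Sigma=\sum_a2^{-u_a}S_a,\qquad\psi(t)=1-\big(H_{t+1}(\Sigma\mid\mathcal{T})-H_t(\Sigma\mid\mathcal{T})\big)\in[0,1].
\]
The difference $H_{t+w}-H_t$ is a conditional entropy, so further conditioning decreases it. Condition on all copies except the $a$-th, and on the $\sigma$-algebra $\mathcal{E}$ of that copy. Then (\ref{eq:window}) shows that $\sum_{t\in I}\psi(t)\leq L+O(1)$ on each interval
\[
I=[jL+3w+u_a,\ jL+4w+u_a),\qquad j\text{ good}.
\]
A finite union of intervals has a subcover of multiplicity at most two. So, for large $w$ and $s_0$, the sum of $\psi$ over the covered $t<\ell$ is at most $\kappa\ell/4$.

By (\ref{eq:spread}), if $s_0$ is large, the good blocks $[jL,(j+1)L)$ occupy a proportion at least $\alpha/3$ of every interval of length $s$ in $[0,\ell)$. Choose the $u_a$ independently and uniformly. Each $t\in[s+3w,\ell)$ is then uncovered with probability at most $(1-\alpha/3)^{r_0}$. For large $r_0$ and $s_0$, the expected number of uncovered $t<\ell$ is at most $\kappa\ell/2$. We conclude that
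\[
\E_uH_\ell(\Sigma\mid\mathcal{T})\geq(1-3\kappa/4)\ell.
\]
Since $m$ is a power of $2$, the same bound holds for $m\Sigma$. This vector is a sum of $r$ terms $A_iX_i$, where each $A_i$ has the law of $A$ and, given all the $A_i$, each $X_i$ has the law of $X$. Apply Lemma \ref{lem:ruzsa} conditionally, and increase $s_0$ to absorb the error $O(r)$.
\end{proof}

\subsection{Irreducible microstates.}

Let $M$ be large. Fix a generating $n$-tuple $X$ with $\|X_i\|<1$ and $\delta_0(X)>1$, and a hyperfinite subfactor $R\subset M$ with $R'\cap M=\mathbb{C}$ \cite{P1}. Let $\A$ be the universal unital $C^*$-algebra generated by self-adjoint contractions $x_1,\dots,x_n$ and unitaries $v_1,v_2,\dots$. Map $\A$ to $M$ by sending $x_i$ to $X_i$ and the $v_j$ to a $\|\cdot\|_2$-dense sequence of unitaries of $R$. We also write $\tau$ for the induced trace on $\A$.

A \emph{model} is a sequence of finite nonempty sets $\Xi_k$ of unital representations $\A\to M_{N_k}$ with the following properties.
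\begin{enumerate}
\item[(M1)] The matrices $\pi(v_j)$ do not depend on $\pi\in\Xi_k$.
\item[(M2)] For every choice of $\pi_k\in\Xi_k$, we have $\tr\circ\pi_k\to\tau$ pointwise.
\item[(M3)] For every such choice and every free ultrafilter $\omega$, the resulting copy of $M$ in $\prod_\omega M_{N_k}$ has trivial relative commutant.
\end{enumerate}
Subsequences of models are models. A probability measure on $\Xi_k$ turns a tuple $y$ in $\A$ into a random vector $\pi(y)$, which we also denote by $y$.

\begin{lem}\label{lem:model}
There is $\alpha>0$ such that, for arbitrarily large $t$, some model satisfies $H_t(x)\geq\alpha t$ for the uniform measures on all the $\Xi_k$.
\end{lem}

\begin{proof}
For a neighborhood $O$ of the law of $X$, let $\Gamma(O,N)$ consist of the tuples of $N\times N$ contractions with law in $O$. Cover this set by $\epsilon$-neighborhoods of unitary orbits. Let $h(\epsilon,O)$ be the upper limit of $N^{-2}$ times the logarithm of the least number needed, and let $h(\epsilon)=\inf_Oh(\epsilon,O)$. Covering $U(N)$ gives $K_t(X)\leq h(2^{-t-1})+t+O(1)$. The function $h$ is monotone. So for some $\alpha>0$ and arbitrarily large $t$, it has a continuity point $\epsilon\in(2^{-t},2^{1-t})$ with $h:=h(\epsilon)\geq2n\alpha t$.

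Fix $j\geq2$. Choose $\epsilon'<\epsilon$ and $O'$ with $h(\epsilon',O')<(1+\frac1{2j})h$. Call a microstate \emph{$j$-decomposable} if it commutes up to $\gamma_j$ in $\|\cdot\|_2$ with a projection of trace in $[1/j,1-1/j]$. Since $M$ has a unique trace, an ultraproduct argument lets us choose $\gamma_j$ and a neighborhood $O_j$ so that, for such a microstate with law in $O_j$, both compressions have law in $O'$. We may also require that the microstate be within $\epsilon-\epsilon'$ of the direct sum of the compressions.

The block sizes satisfy $N_1^2+N_2^2\leq(1-1/j)N^2$. Covering each block separately, we see that for large $N$ these microstates are covered by at most $N2^{(1-1/(2j))hN^2}$ orbit neighborhoods of radius $\epsilon$.

At stage $k\geq2$, take a small neighborhood $O\subset O_2\cap\dots\cap O_k$. Take a large $N=N_k$ for which $\Gamma(O,N)$ requires at least $2^{(1-1/(4k))hN^2}$ such neighborhoods. Remove the $j$-decomposable microstates for all $j\leq k$. What remains contains at least $2^{hN^2/2}$ microstates with $\epsilon$-separated orbits.

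If $O$ is small enough, each of these extends to a microstate for $X$ and the images of $v_1,\dots,v_k$, to any prescribed accuracy. Sufficiently accurate microstates for elements of $R$ are approximately unitarily conjugate. So after conjugating and perturbing the extension, we may use the same unitaries $\pi(v_1),\dots,\pi(v_k)$ for all of them. Send the remaining $v_j$ to $1$. This defines $\Xi_k$ with (M1) and (M2), and the vectors $[\pi(x)]_t$ are distinct. A nontrivial projection in a relative commutant would make infinitely many $\pi_k$ $j$-decomposable for a fixed $j$, so (M3) holds as well.
\end{proof}

For even $J$, identify $\A_{sa}^J$ with $\A^{J/2}$ through real and imaginary parts. A \emph{twist} is a map $Ty=a\,\sigma(y)\,b$, where $\sigma$ is a signed permutation of the $J$ self-adjoint coordinates and $a,b\in\A$ are unitaries. It multiplies the largest operator norm in a tuple by at most $2$. In each representation it induces an orthogonal map $T_\pi$ with $\pi(Ty)=T_\pi\pi(y)$.

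\begin{lem}\label{lem:mix}
Given a model, an even $J$ and $\eta>0$, there is a finitely supported random twist $T$ such that $T_\pi$ is $\eta$-mixing for all large $k$ and all $\pi\in\Xi_k$.
\end{lem}

\begin{proof}
An operator with $\|C\|_2\leq1$ is the sum of one with operator norm at most $4/\eta$ and one with $\|\cdot\|_1\leq\eta/4$. So it suffices, given $\epsilon>0$, to arrange that $\|\E[T_\pi CT_\pi^{-1}]-\tr(C)1\|_2\leq2\epsilon$ for all contractions $C$. Averaging over $\sigma$ replaces $C$ by $1\otimes C_0$, where the complexification of $C_0$ is a contraction in $M_N\otimes M_N^{op}$. We treat the two tensor legs separately.

Let $u_i=\pi(e^{\sqrt{-1}x_i})$ and $\Phi=\frac1{4n}\sum_i(2+\Ad u_i+\Ad u_i^*)$, acting on the first leg. We claim that for some $r$, all large $k$, all $\pi\in\Xi_k$ and all contractions $C_0$,
\[
\|\Phi^r(C_0)-1\otimes(\tr\otimes\mathrm{id})(C_0)\|_2\leq\epsilon.
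\]
Otherwise, for each $r$ there is an arbitrarily large $k$ for which this difference, call it $B$, has $\|B\|_2>\epsilon$. We have $\|B\|\leq2$ and, since $0\leq\Phi\leq1$ on $L^2$, also $\langle(1-\Phi)B,B\rangle\leq4/r$.

Write $B=\sum b_\nu\otimes e_\nu$ with the $e_\nu$ orthonormal, and set $b=\sum\gamma_\nu b_\nu$ with independent standard complex Gaussians $\gamma_\nu$. Then $\tr b=0$, $\E\|b\|_2^2>\epsilon^2$, and
\[
\E\|b\|_4^4=\Big\|\sum b_\nu^*b_\nu\Big\|_2^2+\Big\|\sum b_\nu b_\nu^*\Big\|_2^2\leq32.
\]
Some realization therefore satisfies
\[
\|b\|_2^2-\frac{\epsilon^2}{128}\|b\|_4^4-\frac{r\epsilon^2}{16}\langle(1-\Phi)b,b\rangle\geq\frac{\epsilon^2}2.
\]
As $r\to\infty$, these matrices stay bounded in $\|\cdot\|_4$ and asymptotically commute with the $u_i$. They define a nonzero $M$-central vector of trace zero in $L^2$ of the ultraproduct, contradicting (M3).

The second leg is handled in the same way. We may thus take $\sigma$ uniform and take $a,b$ to be independent lazy random walks of sufficient length.
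\end{proof}

\subsection{Magnification.}

The next lemma moves the information carried by a tuple between two fine scales up to scale one, without lengthening the tuple.

\begin{lem}\label{lem:magnify}
For $\epsilon>0$ and all sufficiently large $\ell$ the following holds. Let $0\leq t_1\leq t_2\leq\ell$, and let $y$ be a $J$-tuple of contractions in $\A$. There is a $J$-tuple $z$ of contractions in $\A$ such that in every model, for all large $k$ and every probability measure on $\Xi_k$,
\[
H_{t_2}\big(y\mid[y]_{t_1},[z]_{t_2-t_1}\big)\leq\epsilon\ell.
\]
\end{lem}

\begin{proof}
By subadditivity we may assume that $J=1$. Let $B$ be a large integer, and put $\kappa=B^{-2}$, $s=\lceil\ell/B\rceil$ and $p=4^s$. For $a_1,\dots,a_p$ among the $v_j$, define
\[
w_j=a_1e^{iy}a_2e^{iy}\cdots a_je^{iy},\qquad F(y)=\operatorname{Re}w_p.
\]
By (M1), $F$ is given by a single map on $M_N^{sa}$ for all $\pi\in\Xi_k$. Its derivative is $\mathcal{D}=\mathcal{D}_3\mathcal{D}_2\mathcal{D}_1$, where
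\[
\mathcal{D}_1\xi=\int_0^1e^{-i\theta y}\xi e^{i\theta y}\,d\theta,\qquad
\mathcal{D}_2\xi=\sum_{j=1}^pw_j\xi w_j^*,\qquad
\mathcal{D}_3\xi=\frac i2(\xi w_p-w_p^*\xi).
\]

By Popa's independence theorem \cite{P2}, $R^\omega$ contains free Haar unitaries that are jointly free from $M$. We can therefore choose the $a_j$ so that $w_1,\dots,w_p$ are as close in law as we like to free Haar unitaries.

The singular values of $\mathcal{D}_1$ lie in $[\sin1,1]$. For free Haar $w_j$, the singular value distribution of $p^{-1/2}\mathcal{D}_2$ is that of a normalized sum of $p$ free Haar unitaries. By the free central limit theorem it tends to the quarter-circle law. The distribution for $\mathcal{D}_3$ is that of $|\zeta-\zeta'|/2$, with $\zeta,\zeta'$ independent and uniform on the circle. Neither law has an atom at zero. By (M2) and the singular value inequalities for products, there is $C_\kappa$ with the following property. For large $s$, suitable $a_j$ and large $k$, all but a proportion $\kappa$ of the singular values of $\mathcal{D}$ lie in $[2^s/C_\kappa,C_\kappa2^s]$ at every point $\pi(y)$.

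We claim that for $t\geq6s$,
\begin{align}
H_{t-s}\big(F(y)\mid[y]_t\big)&\leq2\kappa s+O_\kappa(1),\label{eq:forward}\\
H_{t+s}\big(y\mid[y]_t,[F(y)]_t\big)&\leq\kappa s+O_\kappa(1).\label{eq:backward}
\end{align}
Condition on $[y]_t$, and fix a possible value $y_0$ in this cell. Put $\xi=y-y_0$, so that $\|\xi\|_2\leq2^{-t}$. Taylor's formula at $y_0$ and H\"older's inequality give
\[
F(y)=F(y_0)+\mathcal{D}\xi+e,\qquad\|e\|_1\leq p^24^{-t},\qquad\|e\|_2\leq2p2^{-t}.
\]
The part of $e$ with eigenvalues exceeding $2^{-t}$ in absolute value has rank at most $4^{-s}N$. Covering these low rank matrices by means of their spectral decompositions gives
\[
H_t(e\mid[y]_t)=O(1+4^{-s}\log p)=O(1).
\]

Let $\Pi$ project onto the span of the right singular vectors of $\mathcal{D}$ whose singular values lie in the above interval. Then $\|\mathcal{D}\Pi\xi\|_2\leq C_\kappa2^{s-t}$. The vector $\mathcal{D}(1-\Pi)\xi$ has norm at most $2^{2s-t}$ and lies in a subspace of relative dimension at most $\kappa$. So (E) gives (\ref{eq:forward}). Conversely, $[F(y)]_t$ and $[e]_t$ determine $\Pi\xi$ to within $O(C_\kappa2^{-s-t})$, while specifying $(1-\Pi)\xi$ to within $2^{-s-t}$ costs at most $\kappa s+O(1)$. This gives (\ref{eq:backward}).

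Put $b_1=\max(6,\lceil t_1/s\rceil)$ and $b_2=\lfloor t_2/s\rfloor$. If $b_2\leq b_1$, then $t_2-t_1=O(s)$ and any $z$ will do. Otherwise iterate the construction, with new coefficients at each step, to obtain $y^{(0)}=y$ and $y^{(j+1)}=F_j(y^{(j)})$. Let $z=y^{(b_1-6)}$.

Starting from $[y]_{b_1s}$, use (\ref{eq:forward}) to recover all the $[y^{(j)}]_{(b_1-j)s}$. Then, starting from $[z]_{(b_2-b_1+6)s}$, use (\ref{eq:backward}) repeatedly to recover $[y^{(j)}]_{(b_2-j)s}$ for decreasing $j$. This ends with $[y]_{b_2s}$ after $O(B^2)$ applications. Adjusting the three scales to those in the statement costs $O(s)$. The total cost is $O(s)+O_B(1)$, which is at most $\epsilon\ell$ if first $B$ and then $\ell$ are large.
\end{proof}

\subsection{Tuples of maximal dimension.}

\begin{lem}\label{lem:full}
For every $J$ there are arbitrarily large $t$ for which some $Y\in\B_J(M)$ has $K_t(Y)\geq(J-1)t$.
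\end{lem}

\begin{proof}
Let $\Lambda_J(t)$ be the supremum of $\limsup_kH_t(y)$ over all models, all probability measures on the $\Xi_k$, and all $J$-tuples $y$ of contractions in $\A$. Put $\rho_J=\limsup_t\Lambda_J(t)/t\leq1$. The sequence $J\rho_J$ is subadditive, so
\[
\rho:=\lim_J\rho_J=\inf_J\rho_J
\]
exists. The tuples $\pi(y)$ are eventually microstates for the image of $y$ in the presence of any finite subset of $M$. It therefore suffices to prove that $\rho=1$.

\emph{Step 1: $\rho>0$.} Fix $B$, and take a model from Lemma \ref{lem:model} with $t$ large. Put $\ell=\lceil t/B\rceil$. Apply Lemma \ref{lem:magnify} to $x$ on each interval $[(b-1)\ell,b\ell]$, $1\leq b\leq B$, with total error at most $\alpha t/4$. Concatenate the results into an $nB$-tuple $z$. The chain rule gives
\[
\alpha t\leq H_t(x)\leq BH_\ell(z)+\alpha t/4+O(1).
\]
Hence $\rho_{nB}\geq\alpha/2$ for every $B$, and $\rho\geq\alpha/2$.

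\emph{Step 2: a nearly extremal tuple.} Suppose that $\rho<1$. Let $r,\eta$ be given by Lemma \ref{lem:sum} for the parameters $\rho/2$ and $\kappa=(1-\rho)/2$. Let $q$ be an integer much larger than $r/\kappa$, and put $\epsilon=\rho/(100q)$. Choose an even $J>1/\epsilon$ with $\rho_J<\rho+\epsilon$. For the rest of the proof all entropies are divided by $JN_k^2$, and all implied constants are absolute.

Since $\rho_{4J}\geq\rho$, for arbitrarily large $\ell$ there are a model, measures on the $\Xi_k$, and four $J$-tuples of contractions such that
\begin{equation}\label{eq:lower}
H_\ell(V,V',W,W')\geq4(\rho-\epsilon)\ell.
\end{equation}
Fix these data with $\ell$ large, and put $s=\lfloor\ell/q\rfloor$. By the definition of $\rho_J$, each fixed $J$-tuple $y$ with entries of norm at most $3$ satisfies
\begin{equation}\label{eq:upper}
H_t(y)\leq(\rho+\epsilon)t+\epsilon\ell,\qquad0\leq t\leq\ell,
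\end{equation}
for large $k$ and \emph{every} measure on $\Xi_k$. Together with Lemma \ref{lem:magnify}, this gives, again for every measure,
\begin{equation}\label{eq:tail}
H_\ell(W)-H_t(W)\leq(\rho+\epsilon)(\ell-t)+2\epsilon\ell,\qquad0\leq t\leq\ell.
\end{equation}

Take $T$ from Lemma \ref{lem:mix}, and let $A=2^{-u}T$ with $u$ independent and uniform on $\{1,\dots,s\}$. Fix $k$ so large that every $T_\pi$ is $\eta$-mixing, that (\ref{eq:tail}) holds, and that (\ref{eq:upper}) holds for the four tuples, for $V+V'$ and $W+W'$, and for the finitely many tuples $V+AW$.

\emph{Step 3: approximate invariance.} Fix a value of $A$. Round the two unitaries occurring in $A_\pi$ to a $2^{-\ell}$-net of $U(N_k)$ in operator norm. This gives a map $\hat A$, depending on $\pi$, which is $2^{-u}$ times an orthogonal map and satisfies $\|\hat A-A_\pi\|=O(2^{-\ell})$. Its entropy is $O(\ell/J)=O(s)$. Define
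\[
Z_1=[V]_\ell+[V']_\ell,\quad Z_2=[W]_\ell+[W']_\ell,\quad Z_3=\big(\hat A,[V]_\ell+[\hat AW]_\ell\big),\quad Z=(Z_1,Z_2,Z_3).
\]
By (\ref{eq:lower}) and (\ref{eq:upper}), each of the four tuples has entropy $\rho\ell+O(s)$ at scale $2^{-\ell}$, and any two of them have mutual information $O(s)$ at that scale. Each $Z_i$ has entropy at most $\rho\ell+O(s)$. Moreover, $Z$ together with either $[V]_\ell$ or $[W]_\ell$ determines all four rounded tuples up to entropy $O(s)$. Therefore
\begin{equation}\label{eq:residual}
H_\ell(V\mid Z)\geq\rho\ell-O(s),\qquad H_\ell(W\mid Z)\geq\rho\ell-O(s).
\end{equation}

For laws $P,Q$ depending on $\pi$, write $P\sim Q$ if $\E_\pi d_\ell(P,Q)=O(s)$. By the triangle inequality, a bounded number of such relations can be chained, and $P\sim Q$ implies $P\sim P$. The relation is preserved when $\hat A$ or its inverse is applied to both sides. Apply (\ref{eq:BSG}) three times, the last time conditionally on $\hat A$. We get
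\[
(V|Z_1)\sim(V'|Z_1),\qquad(W|Z_2)\sim(W'|Z_2),\qquad(V|Z_3)\sim\hat A(W|Z_3).
\]
So each of $(V|Z_1)$, $(V|Z_3)$, $(W|Z_2)$ and $(W|Z_3)$ is related to itself.

Since conditioning decreases entropy, any discrete variable $U$ satisfies
\[
\E\,d\big((U|Z),U\big)\leq d(U,U)+\tfrac12I(U;Z).
\]
Use this inside each fiber of $Z_i$. By (\ref{eq:residual}), each of the four laws just listed is related to the corresponding law conditioned on $Z$. Consequently
\[
(V|Z_1)\sim(V|Z)\sim(V|Z_3)\sim\hat A(W|Z_3)\sim\hat A(W|Z)\sim\hat A(W|Z_2).
\]
The laws $P_\pi=(V|Z_1)$ and $Q_\pi=(W|Z_2)$ do not depend on $A$. Replacing $\hat A$ by $A_\pi$ and averaging over $A$, we obtain
\begin{equation}\label{eq:invariance}
\E_\pi\E_A\,d_\ell(P_\pi,A_\pi Q_\pi)=O(s).
\end{equation}

\emph{Step 4: the contradiction.} By (\ref{eq:lower}) and (\ref{eq:upper}),
\[
\E_\pi H_\ell(Q_\pi)=H_\ell(W\mid Z_2)\geq(2\rho-8\epsilon)\ell-(\rho+3\epsilon)\ell=(\rho-11\epsilon)\ell.
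\]
Each $Q_\pi$ is the law of $W$ under some measure on $\Xi_k$, so (\ref{eq:upper}) and (\ref{eq:tail}) apply to it. In particular $H_\ell(Q_\pi)\leq(\rho+2\epsilon)\ell$. Markov's inequality and (\ref{eq:invariance}) now give a single $\pi$ with
\[
H_\ell(Q_\pi)\geq(\rho-37\epsilon)\ell,\qquad\E_A\,d_\ell(P_\pi,A_\pi Q_\pi)=O(s).
\]
Subtract the upper bounds for the intervals $[0,t]$ and $[t+s,\ell]$. This leaves
\[
H_{t+s}(Q_\pi)-H_t(Q_\pi)\geq\rho s-41\epsilon\ell\geq\rho s/2,\qquad0\leq t\leq\ell-s.
\]
Lemma \ref{lem:sum}, together with (\ref{eq:upper}) for $P_\pi$, yields
\[
(1-\kappa)\ell\leq H_\ell(P_\pi)+O(rs)\leq\rho\ell+O(r\ell/q).
\]
Since $1-\kappa=\rho+\kappa$, this contradicts the choice of $q$.
\end{proof}

To pass to generating tuples, we store generators in a small corner. This device is familiar from the generator problem; see for example \cite{DSSW}.

\begin{lem}\label{lem:generate}
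Let $M$ be any factor, and let $n\geq2$, $X\in\B_n(M)$ and $\epsilon>0$. There are unital matrix units $(e_{ij})_{i,j\leq k}$ in $M$ with $k\geq2$, a generating pair $z\in\B_2(e_{11}Me_{11})$, and a polynomial map
\[
Q:\B_2(e_{11}Me_{11})\to\B_n(M)
\]
with coefficients in $\operatorname{span}(e_{ij})$, such that $\|Q(z)-X\|_2<\epsilon$ and, for every $w$, the algebra $W^*(Q(w))$ contains $w$ and all the $e_{ij}$.
\end{lem}

\begin{proof}
For large $k$, choose matrix units and distinct $\lambda_i\in(-1,1)$ with $\sum\lambda_ie_{ii}$ close to $X_1$. Put $f=1-e_{11}$, and choose $z$ by \cite{O2}. There are self-adjoint polynomials $P_l$, for $2\leq l\leq n$, with $P_l(z)$ close to $X_l$ and $\sup_w\|P_l(w)\|<1$. Indeed, apply Kaplansky's density theorem, lift the resulting contraction to the universal $C^*$-algebra of the matrix units and $w$, and approximate there in norm. For small $\gamma>0$, set
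\[
Q_1(w)=\sum_i\lambda_ie_{ii}+\gamma w_1,\qquad
Q_2(w)=fP_2(w)f+\gamma\Big(w_2+\sum_{i>1}(e_{1i}+e_{i1})\Big),
\]
and $Q_l=P_l$ for $l>2$. Functional calculus of $Q_1(w)$ recovers the $e_{ii}$ and $w_1$. The first row of $Q_2(w)$ then gives $w_2$ and the $e_{1i}$.
\end{proof}

\begin{thm}\label{thm:main}
Let $M$ be a II$_1$ factor having a finite generating set with $\delta_0>1$. Then for every $n\geq2$, the set
\[
\{X\in\B_n(M):W^*(X)=M\text{ and }\delta_0(X)=n\}
\]
contains a dense $G_\delta$ subset of $\B_n(M)$.
\end{thm}

\begin{proof}
The generating tuples form a $G_\delta$ set, which is dense by Lemma \ref{lem:generate}. Let $G_j$ be the union of the open balls of radius $2^{-t}$ about the tuples $X'$ with $K_t(X')\geq(n-1/j)t$, taken over all $t\geq j$. By (K1) and (K2), every $X\in\bigcap_jG_j$ has $\delta_0(X:M)=n$. By (K3) and Baire's theorem, it remains to see that $G_j$ is dense.

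Fix $X\in\B_n(M)$ and $\gamma\in(0,1)$, and take an integer $B>j(n+1)$. For arbitrarily large $t$, Lemma \ref{lem:full} gives $Y_1,\dots,Y_B\in\B_n(M)$ with $K_t(Y_1,\dots,Y_B)\geq(nB-1)t$. Put $X_b'=(1-\gamma)X+\gamma Y_b$. The $Y_b$ are recovered from $X$ and the $X_b'$ by a fixed linear map, so
\begin{equation}\label{eq:perturb}
\sum_{b=1}^BK_t(X_b')\geq(nB-n-1)t-O_{n,B,\gamma}(1).
\end{equation}
For large $t$, one of the $X_b'$ lies in $G_j$. It is within $2\gamma$ of $X$.
\end{proof}

\section{Some Applications.}\label{sec:app}

\begin{cor}\label{cor:values}
If $M$ is large, $n\geq2$ and $1\leq d\leq n$, then $M$ is generated by an $n$-tuple $X$ with $\delta_0(X)=d$.
\end{cor}

\begin{proof}
The case $d=n$ is Theorem \ref{thm:main}.

Suppose that $1<d<n$. Choose $k$ with $1+2/k^2<d<n(1-2/k)$. Fix $k\times k$ matrix units and a generating pair $z\in\B_2(e_{11}Me_{11})$, and put $f=1-e_{11}$. Let $\mathcal{P}$ be the $*$-algebra generated by $z$ and the matrix units. By (K1) and (K4), every tuple $Y$ in $\mathcal{P}$ has $\delta_0(Y:M)\leq1+2/k^2<d$. Set
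\[
X^{(0)}=\Big(\sum_ii\,e_{ii}+z_1/4,\ \ z_2+\sum_{i>1}(e_{1i}+e_{i1}),\ \ 0,\dots,0\Big).
\]

There is $\gamma\in(0,1)$ such that $X=X^{(0)}+Y$ generates $M$ whenever the entries of $Y$ lie in $fMf$ and have norm at most $\gamma$. Indeed, $e_{11}$ remains a spectral projection of $X_1$, so $W^*(X)\supset e_{11}Me_{11}$. The spectral projection $p_i$ of $X_1$ near $i>1$ is close in norm to $e_{ii}$. Hence the polar part of $e_{11}X_2p_i$ is a partial isometry from $p_i$ onto $e_{11}$, and $W^*(X)=M$.

We construct $X^{(j)}\in\mathcal{P}^n$ inductively. Choose $t_j$ so large that $K_t(X^{(j)})\leq dt$ for all $t\geq t_j$, and put $\gamma_j=\gamma2^{-t_j-j-1}$. Compressing a $J$-tuple by $f$ reduces $K_t$ by at most $(1+2J/k)t+O(1)$. To see this, cover the microstates of $f$ and then the omitted matrix entries. So the argument for (\ref{eq:perturb}) gives $t\geq t_j$ and a tuple $Y$ of contractions in $fMf$ such that $K_t(X^{(j)}+\gamma_jY)-dt$ is as large as we wish. By Kaplansky's theorem and (K2), we may take $Y\in\mathcal{P}^n$. Consider
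\[
g(\theta)=\sup_{t\geq t_j}\big(K_t(X^{(j)}+\theta Y)-dt\big),\qquad0\leq\theta\leq\gamma_j.
\]
Then $g(0)\leq0<g(\gamma_j)$. Since $\delta_0(X^{(j)},Y:M)<d$, the terms with $t$ beyond some $t^*$ are negative for all $\theta$. Increase $\theta$ in steps of at most $2^{-t^*}$, and stop when $g$ first becomes positive. By (K2), at that point $0<g(\theta)\leq C_n$. Set $X^{(j+1)}=X^{(j)}+\theta Y$, and require $t_{j+1}>t^*$.

The limit $X$ generates $M$, and $\|X-X^{(j+1)}\|_2\leq2^{-t_{j+1}}$. By (K2), the maximum of $K_t(X)-dt$ on each interval $[t_j,t_{j+1}]$ lies in $[-C_n,2C_n]$. Thus $\delta_0(X)=d$.

Finally let $d=1$. Start with any $z^{(0)}\in\B_n(M)$, and apply Lemma \ref{lem:generate} repeatedly, each time in the corner just obtained. This gives decreasing projections $e_j$ with $\tau(e_j)\leq2^{-j}$, generating pairs $z^{(j)}$ of $e_jMe_j$ for $j\geq1$, and polynomial maps $Q_j$ with $Q_j(z^{(j+1)})$ as close to $z^{(j)}$ as we wish. If the errors decrease fast enough, the limits
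\[
w^{(j)}=\lim_iQ_j\circ\dots\circ Q_{i-1}(z^{(i)})
\]
exist and satisfy $w^{(j)}=Q_j(w^{(j+1)})$.

Let $B_j$ be the matrix algebra generated by the first $j$ systems of matrix units. Then $B_j$ and $z^{(j)}$ generate $M$. We can therefore also arrange that $W^*(B_j,w^{(j)})$ comes within $1/j$ of the first $j$ terms of a fixed dense sequence in $M$. This algebra is contained in $W^*(w^{(0)})$, so $w^{(0)}$ generates $M$. By (K1), (K3) and (K4), we have $1\leq\delta_0(w^{(0)})\leq1+2\cdot4^{-j}$ for every $j$.
\end{proof}

\begin{thm}\label{thm:schreier}
Let $M_0\subset M_1$ be a finite index inclusion of II$_1$ factors with separable predual. Then $M_0$ is large if and only if $M_1$ is large. Moreover, for every finite generating set of either factor there is a finite generating set of the other such that
\[
\delta_0(S_0)-1=[M_1:M_0]\,(\delta_0(S_1)-1).
\]
\end{thm}

\begin{proof}
We first show that if $P$ is large and $Q\subset ePe$ has finite index, where $e$ is a nonzero projection, then $Q$ is large. Using a Pimsner--Popa basis \cite{PP} and partial isometries, we can write $P=\sum_ia_iQb_i$ for finitely many $a_i,b_i\in P$. Let $C$ be the number of their real and imaginary parts. By Theorem \ref{thm:main}, there is a tuple $X$ with $\delta_0(X:P)=C+3$. It is a polynomial in the $a_i,b_i$ and a tuple $Z$ in $Q$. By (K1), $\delta_0(Z:P)\geq3$. By (K4),
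\[
\delta_0(Z:Q)\geq\delta_0(Z:ePe)\geq2,
\]
so $Q$ is large.

This shows that $M_0$ is large if $M_1$ is. Conversely, the basic construction realizes $M_1$ as a finite index subfactor of a corner of $P=M_k(\mathbb{C})\otimes M_0$, for some $k$. Tensoring microstates with $M_k(\mathbb{C})$ gives
\[
\delta_0(1\otimes X:P)\geq k^{-2}\delta_0(X:M_0).
\]
If $M_0$ is large, Theorem \ref{thm:main} with $n>k^2$ shows that $P$ is large, and hence so is $M_1$.

The two factors are also simultaneously $R^\omega$-embeddable. By (K3) and Corollary \ref{cor:values}, the set of values of $\delta_0$ on generating sets is therefore the same for both. It is one of
\[
\{-\infty\},\qquad\{1\},\qquad[1,\infty).
\]
The map $d\mapsto1+[M_1:M_0](d-1)$ takes each of these sets onto itself.
\end{proof}

\begin{cor}
Let $M$ be a free group factor, or let $M=L(G)$ for a finitely presented sofic ICC group $G$ with $\beta_1^{(2)}(G)>0$. Then for each $n\geq2$, every finite index subfactor of $M$, and every crossed product of $M$ by an outer action of a finite group, is generated by $n$ self-adjoint elements of free entropy dimension $n$.
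\end{cor}

\begin{proof}
The factor $M$ is large, by \cite{V3} in the first case. In the second case this follows from \cite[Theorem C]{S2}, which gives $\delta_0=1+\beta_1^{(2)}(G)$ for the group generators. Now apply Theorems \ref{thm:schreier} and \ref{thm:main}.
\end{proof}

\begin{thebibliography}{BKSSW10}

\bibitem[BKSSW10]{BKSSW} B. Barak, G. Kindler, R. Shaltiel, B. Sudakov and A. Wigderson, \emph{Simulating independence: new constructions of condensers, Ramsey graphs, dispersers, and extractors}, J. ACM \textbf{57} (2010).

\bibitem[Bou10]{B} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. \textbf{112} (2010), 193--236.

\bibitem[DSSW08]{DSSW} K. Dykema, A. Sinclair, R. Smith and S. White, \emph{Generators of II$_1$ factors}, Oper. Matrices \textbf{2} (2008), 555--582.

\bibitem[GG23]{GG} A. Garcia Guinto, \emph{Schreier's formula for some free probability invariants}, arXiv:2307.13867.

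\bibitem[GGMT25]{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. \textbf{201} (2025), 515--549.

\bibitem[GMT23]{GMT} B. Green, F. Manners and T. Tao, \emph{Sumsets and entropy revisited}, arXiv:2306.13403.

\bibitem[Hay18]{Hay} B. Hayes, \emph{1-bounded entropy and regularity problems in von Neumann algebras}, Int. Math. Res. Not. (2018), 57--137.

\bibitem[He20]{He} W. He, \emph{Orthogonal projections of discretized sets}, J. Fractal Geom. \textbf{7} (2020), 271--317.

\bibitem[Hoc14]{H} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014), 773--822.

\bibitem[Jun03a]{J1} K. Jung, \emph{A free entropy dimension lemma}, Pacific J. Math. \textbf{211} (2003), 265--271.

\bibitem[Jun03b]{J2} K. Jung, \emph{The free entropy dimension of hyperfinite von Neumann algebras}, Trans. Amer. Math. Soc. \textbf{355} (2003), 5053--5089.

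\bibitem[Jun04]{J3} K. Jung, \emph{Some free entropy dimension inequalities for subfactors}, arXiv:math/0410594.

\bibitem[Jun16]{J4} K. Jung, \emph{The rank theorem and $L^2$-invariants in free entropy: global upper bounds}, arXiv:1602.04726.

\bibitem[Ope26a]{O1} OpenAI, \emph{An isomorphism of the free group factors}, preprint, September 2026, github.com/openai/math.

\bibitem[Ope26b]{O2} OpenAI, \emph{Relative generation and the generator problem for finite factors}, preprint, September 2026, github.com/openai/math.

\bibitem[PP86]{PP} M. Pimsner and S. Popa, \emph{Entropy and index for subfactors}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 57--106.

\bibitem[Pop81]{P1} S. Popa, \emph{On a problem of R. V. Kadison on maximal abelian $*$-subalgebras in factors}, Invent. Math. \textbf{65} (1981), 269--281.

\bibitem[Pop14]{P2} S. Popa, \emph{Independence properties in subalgebras of ultraproduct II$_1$ factors}, J. Funct. Anal. \textbf{266} (2014), 5818--5846.

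\bibitem[Shl22]{S1} D. Shlyakhtenko, \emph{A inequality for non-microstates free entropy dimension for crossed products by finite abelian groups}, arXiv:2201.09503.

\bibitem[Shl26]{S2} D. Shlyakhtenko, \emph{Vanishing of the first $L^2$-Betti number and $W^*$-equivalence}, arXiv:2612.45955.

\bibitem[Voi94]{V2} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, II}, Invent. Math. \textbf{118} (1994), 411--440.

\bibitem[Voi96]{V3} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory, III}, Geom. Funct. Anal. \textbf{6} (1996), 172--199.

\end{thebibliography}

\end{document}
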